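\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Cg}{\operatorname{Cg}}
\newcommand{\maj}{\operatorname{maj}}
\def\Dj{\mbox{\raise0.3ex\hbox{-}\kern-0.4em D}}
\renewcommand{\labelenumi}{($\roman{enumi}$)}

\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{On the restricted Quackenbush conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We refute the restricted Quackenbush conjecture with a six-element algebra, and we prove that the conjecture holds for all finite Taylor algebras.
\end{abstract}

\keywords{residually finite variety, residual bound, subdirectly irreducible algebra, Taylor term, tame congruence theory}
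\subjclass{08B26, 08B05, 08A30}

\maketitle

\section{Background, History and Overview}

In 1971, R.~Quackenbush \cite{Q} asked whether the variety generated by a finite algebra can contain arbitrarily large finite subdirectly irreducible algebras without containing an infinite one. R.~McKenzie \cite{M} showed that it can, but his algebra has infinitely many fundamental operations. The assertion that there is no such algebra in a finite signature is known as the restricted Quackenbush conjecture, and to our knowledge it has remained open. We show that it is false: there is a counterexample with six elements. We also show that it is true for every finite algebra with a Taylor term. More precisely, in any counterexample all sufficiently large subdirectly irreducible algebras have monoliths of type $\mathbf 1$.

Several cases of the conjecture were known. W.~Taylor \cite{T} proved it for congruence regular and permutable varieties, Freese and McKenzie \cite{FM} for congruence modular varieties, and Hobby and McKenzie \cite{HM} for varieties which omit the types $\mathbf 1$ and $\mathbf 5$. Kearnes \cite{Kcard} bounded the subdirectly irreducible algebras under restrictions on their type labeling, and Kearnes and Kiss \cite{KKweak} settled the E-minimal and the strongly nilpotent algebras. None of these last four results needs a finite signature. The closest predecessor of our positive theorem does need it: Kearnes and Willard \cite{KW} proved the conjecture for varieties which omit the types $\mathbf 1$ and $\mathbf 2$. (Their theorem covers all congruence meet-semidistributive varieties in a finite signature, including those which are not finitely generated.) Among Taylor varieties, this left the ones in which the types $\mathbf 2$ and $\mathbf 5$ occur together.

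That mixture of types is the subject of the paper \cite{SMB} by \Dj api\'c, Markovi\'c, McKenzie and Proki\'c on semilattices of Mal'cev blocks. They treat the semilattice part of an algebra by the methods of the meet-semidistributive case. What remains of a Mal'cev chain they push into a single block, where the Mal'cev operation contracts it to one step. We use this contraction in Lemma~\ref{onestep}. For the positive theorem we show that residual finiteness imposes a similar division on every minimal set which is not of type $\mathbf 1$. The semilattice part is then bounded by compactness, and the rest by contracting chains inside one Mal'cev block. For the counterexample we place affine blocks over a Boolean algebra, but give the algebra only a generating set of translations of the blocks and withhold their Mal'cev operation. A long passage through a block can then no longer be contracted.

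Section 2 fixes the notation and lists the facts we quote. In Section 3 we define the six-element algebra and find large subdirectly irreducible algebras in its variety, and in Section 4 we prove that there are no infinite ones. These two sections are elementary and independent of the later ones.

Section 5 contains the compactness argument, which takes over the role of the one in \cite{KW}. It concerns rectangular sets. The idea that residual smallness forces a form of rectangularity in type $\mathbf 5$ is McKenzie's, see \cite{KS}. Section 6 bounds the algebras with nonabelian monoliths and Section 7 those with monoliths of type $\mathbf 2$. The subpower constructions in these two sections adapt the ones in \cite{FM}, \cite{HM}, \cite{Kcard} and \cite{KKtails}.

\section{Preliminaries}

\subsection{Universal Algebra}

Our terminology follows \cite{ALV}. Algebras are not assumed to be finite or idempotent. We write $\V(\m A)$ for the variety generated by $\m A$, and $\m F_{\V}(k)$ for the free algebra of rank $k$ in $\V$. A variety is \emph{residually finite} if its subdirectly irreducible members are finite, and it has a \emph{finite residual bound} if some integer bounds their sizes. The restricted Quackenbush conjecture says that the first property implies the second for $\V(\m A)$, whenever $\m A$ is finite and has a finite signature.

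The \emph{index} of an equivalence relation is the number of its classes. The relation \emph{saturates} a set if that set is a union of classes. By Birkhoff's subdirect representation theorem, $\V$ is residually finite iff the following holds:
\begin{itemize}
\item[(RF)] If $\sigma$ is a congruence of $\m C\in\V$ and $(c,d)\in C^2\setminus\sigma$, then some congruence $\psi\supseteq\sigma$ of finite index omits $(c,d)$.
\end{itemize}
It is enough to verify (RF) when $\sigma$ is the equality relation.

A pair $(c,d)$ lies in the congruence generated by a set $\Sigma$ of pairs iff $c$ and $d$ are joined by a \emph{Mal'cev chain}. This is a finite sequence in which any two consecutive members form a set $\{p(a),p(b)\}$, with $(a,b)\in\Sigma$ and $p$ a unary polynomial. The next classical fact is the one that contracts such chains in Section~6 of \cite{SMB}.

\begin{lm}\label{malcev}
A reflexive binary relation which is preserved by a Mal'cev operation is an equivalence relation.
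\end{lm}

\begin{proof}
The operation sends the pairs $(a,a),(a,b),(b,b)$ to $(b,a)$, and the pairs $(a,b),(b,b),(b,c)$ to $(a,c)$.
\end{proof}

\subsection{Tame Congruence Theory}

This subsection is needed only in Sections 6 and 7. Let $\m B$ be a finite algebra and $\theta\prec\theta^*$ a cover in its congruence lattice. Any $(\theta,\theta^*)$-minimal set $U$ is the range of a unary polynomial $e$ with $e\circ e=e$. By a \emph{polynomial of $U$} we mean a polynomial of $\m B$ with all values in $U$, restricted to $U$. For a congruence $\alpha$, two unary polynomials of $U$ are \emph{$\alpha$-twins} if they can be written as $r(x,\bar b)$ and $r(x,\bar b')$, where $r$ is a polynomial with all values in $U$ and the tuples $\bar b,\bar b'$ are $\alpha$-related in each coordinate.

The \emph{traces} of $U$ are the $\theta^*|_U$-classes which contain more than one $\theta|_U$-class. At least one exists, and their union is the \emph{body}. We use the following facts from \cite{HM} (Chapter 2 and Lemmas 4.15, 4.17 and 4.20).

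\begin{itemize}
\item[(T1)] A unary polynomial of $U$ is either a permutation of $U$, or it is \emph{collapsing}, which means that it maps $\theta^*|_U$ into $\theta$. A permutation has a polynomial inverse. So it maps the body onto itself, and it cannot move a pair from outside a congruence into that congruence.
\item[(T2)] In the types $\mathbf 3$ and $\mathbf 4$ the body is one trace with two elements. Each of them is a two-sided neutral element for some binary polynomial of $U$.
\item[(T3)] In type $\mathbf 5$ the body is one trace, which modulo $\theta$ is polynomially equivalent to a two-element semilattice. It contains an element $1$ which is a $\theta|_U$-class by itself and is a two-sided neutral element for some binary polynomial of $U$. Consequently, every polynomial permutation of $U$ fixes $1$.
\item[(T4)] In type $\mathbf 2$ each trace is, modulo $\theta$, polynomially equivalent to a vector space. There is a ternary polynomial $d$ of $U$ such that, for all $a,b$ in the body, $d(x,a,a)=x=d(a,a,x)$ holds on $U$, and $d(x,a,b)$, $d(a,x,b)$, $d(a,b,x)$ are permutations of $U$.
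\end{itemize}
The type of a cover does not change when $\theta$ is factored out (\cite{HM}, Corollary 5.3). A locally finite variety omits type $\mathbf 1$ iff it has a Taylor term (\cite{HM}, Lemma 9.4 and Theorem 9.6).

\section{A six-element algebra}

\begin{df}\label{Edef}
The algebra $\m E$ has the universe $\{0,1,2,3,4,5\}$, the unary operations
\[
\begin{array}{c|cccccc}
x&0&1&2&3&4&5\\\hline
s(x)&0&1&0&1&0&0\\
t(x)&0&0&1&1&0&0\\
u(x)&0&0&0&0&1&0\\
v(x)&0&0&0&0&0&1
\end{array}
\]
and the following eight operations. The arithmetic is that of the integers, and $\maj$ is the majority function on $\{0,1\}$.
\begin{align*}
\neg x&=1-s(x), & x\wedge y&=s(x)s(y),\\
g(x)&=s(x)+2, & k(x,y)&=v(x)+2s(y),\\
i(x,y)&=4u(x)s(y), & j(x,y)&=5v(x)s(y),
\end{align*}
\[
m(x,y,z)=5\maj(v(x),v(y),u(z)),
\]
\[
x*y=\begin{cases}4-x,&\text{if }x\in\{1,3\}\text{ and }y=4,\\ x,&\text{otherwise.}\end{cases}
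\]
\end{df}

The set $\{0,1\}$ is a Boolean algebra under $\wedge$ and $\neg$. We use $0$, $1$, $\vee$, $\maj$ and the symmetric difference $\oplus$ also as names for the usual Boolean terms.

\begin{prp}\label{large}
For every $n\geq1$, the variety $\V(\m E)$ contains a finite subdirectly irreducible algebra with at least $2^n$ elements.
\end{prp}

\begin{proof}
Let $P$ be the set of all $x=(x_0,x_1,\dots,x_n)\in E^{n+1}$ such that
\begin{itemize}
\item[(a)] $x_0\neq4$ and at most one entry of $x$ is $4$, and
\item[(b)] at least one of $x_1,\dots,x_n$ is different from $5$.
\end{itemize}
We check that $P$ is a subuniverse. The value $4$ is produced only by $i$ and $*$, and only when the first argument is $4$. Apart from $m$, the value $5$ is produced only by $j$ and $*$, and only when the first argument is $5$. Suppose that $x,y,z\in P$ and $m(x,y,z)$ violates (b). Choose $l,l'\geq1$ with $x_l\neq5$ and $y_{l'}\neq5$. Then $z_l=z_{l'}=4$, so $l=l'$. But then the $l$th entry of $m(x,y,z)$ is $0$, a contradiction.

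Put
\[
H=\{x\in P: x_0\in\{2,3\}\text{ and }x_1,\dots,x_n\in\{1,3\}\}.
\]
Let $\theta$ relate two members of $P$ if they agree in the coordinates $1,\dots,n$ and either both or neither belong to $H$. For $x,y\in P$ we have $x*y\in H$ iff $x\in H$, because $y_0\neq4$. We have $g(x)\in H$ iff $x_1,\dots,x_n\in\{1,3\}$. By (b), $k(x,y)$ is never in $H$. The other operations of $\m E$ omit the values $2$ and $3$, so their values are not in $H$ either. Hence $\theta$ is a congruence of $\m P$.

Let $\hat0$ and $\hat1$ be the constant tuples and let $c=(3,1,\dots,1)$. Then $c\in H$ and $\hat1\notin H$. Choose a congruence $\psi\supseteq\theta$ maximal with respect to omitting $(\hat1,c)$. The algebra $\m P/\psi$ is subdirectly irreducible. We will be done when we show that $\psi$ separates any two tuples $b,b'\in\{0,1\}^{n+1}$ which differ in some coordinate $l\geq1$.

Suppose that $b\mathrel\psi b'$. Let $a$ have the entry $0$ at $l$ and $1$ elsewhere. Then
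\[
a=a\vee(b\oplus b)\mathrel\psi a\vee(b\oplus b')=\hat1,
\]
and so also $\neg a\mathrel\psi\hat0$. Let $y$ have the entry $0$ at $l$ and $5$ elsewhere. For $1\leq r\leq n$, let $z^r$ have the entry $4$ at $r$ and $0$ elsewhere. These tuples are in $P$. Consider the polynomial
\begin{equation}\label{longpoly}
p(x)=(\dots((g(x)*z^1)*z^2)*\dots)*z^n.
\end{equation}
We have $p(\hat1)=c$. Both $p(a)$ and $k(y,\neg a)$ have the entry $2$ at $l$ and the entry $1$ at the other coordinates among $1,\dots,n$. So neither is in $H$, and they are $\theta$-related. Therefore
\[
\hat1\mathrel\psi a=k(y,\hat0)\mathrel\psi k(y,\neg a)\mathrel\theta p(a)\mathrel\psi p(\hat1)=c,
\]
contrary to the choice of $\psi$.
\end{proof}

\section{The variety $\V(\m E)$ is residually finite}

Throughout this section, $\m C$ is an arbitrary member of $\V(\m E)$, finite or infinite. Each identity we use can be read off from Definition~\ref{Edef}.

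The set $B=s(C)$ is a Boolean algebra under $\wedge$ and $\neg$, and $s$ is the identity map on it. The operations $s,t,u,v,\wedge,\neg$ take all their values in $B$. Define
\[
\pi:C\to B^4,\qquad\pi(x)=(s(x),t(x),u(x),v(x)).
\]
For an ideal $J$ of $B$, we write $x\sim_Jy$ if $\pi(x)$ and $\pi(y)$ agree modulo $J$ in each coordinate.

\begin{lm}\label{simJ}
The relation $\sim_J$ is a congruence of $\m C$. It has finite index if $B/J$ is finite.
\end{lm}

\begin{proof}
On $\m E$ the map $\pi$ is injective, and every operation on $\{0,1\}$ is given by a Boolean term. So for each fundamental operation $f$, each coordinate of $\pi(f(x_1,\dots,x_r))$ equals a Boolean term in the coordinates of $\pi(x_1),\dots,\pi(x_r)$. These equalities are identities of $\m E$, hence they hold in $\m C$. The index of $\sim_J$ is at most $|B/J|^4$.
\end{proof}

Let $X=u(C)$ and $Y=v(C)$. The identities
\[
u(i(x,y))\approx u(x)\wedge s(y)\quad\text{and}\quad v(j(x,y))\approx v(x)\wedge s(y)
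\]
show that $X$ and $Y$ are downward closed subsets of $B$ which contain $0$. From $v(m(x,y,z))\approx\maj(v(x),v(y),u(z))$ we get
\begin{equation}\label{majclosed}
\maj(b,b',a)\in Y\quad\text{for all }b,b'\in Y\text{ and }a\in X.
\end{equation}

\begin{lm}\label{helly}
Suppose that $1\notin Y$ and that $1$ is a join of finitely many members of $X$. Then $B$ has an ideal $J$ such that $B/J$ is finite and no member of $Y$ equals $1$ modulo $J$.
\end{lm}

\begin{proof}
By Zorn's Lemma there is an ideal $J$ maximal with the property that $\neg y\notin J$ for all $y\in Y$. We denote images in $B/J$ by bars, so $1\notin\overline Y$.

Every $\bar b\neq1$ belongs to $\overline Y$. Indeed, $\neg b\notin J$, so the ideal generated by $J$ and $\neg b$ contains $\neg y$ for some $y\in Y$. Thus $\bar b\leq\bar y$, and $\bar b$ is the image of $b\wedge y\in Y$.

Let $a\in X$. If there were disjoint nonzero elements $\bar b_1,\bar b_2\leq\bar a$, then \eqref{majclosed} would give $1=\maj(\neg\bar b_1,\neg\bar b_2,\bar a)\in\overline Y$. So $\bar a$ is zero or an atom. The top element of $B/J$ is therefore a join of finitely many atoms, and $B/J$ is finite.
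\end{proof}

Consider the terms $u'(x)=i(x,u(x))$ and $v'(x)=j(x,v(x))$. In $\m E$, the first one fixes $4$, the second one fixes $5$, and each sends all other elements to $0$. The identities
\[
i(x,u(y))\approx i(y,u(x))\quad\text{and}\quad j(x,v(y))\approx j(y,v(x))
\]
imply that in $\m C$
\begin{equation}\label{determined}
u(x)=u(y)\Rightarrow u'(x)=u'(y),\qquad v(x)=v(y)\Rightarrow v'(x)=v'(y).
\end{equation}
Since $x*y\approx x*u'(y)$, the element $x*y$ depends only on $x$ and $u(y)$. For $a\in X$ we may thus define $T_a:C\to C$ by $T_a(x)=x*y$, where $y$ is any element with $u(y)=a$. The identities
\[
\begin{gathered}
(x*y)*y\approx x,\qquad (x*y)*z\approx(x*z)*y,\\
x*y\approx(x*i(y,z))*i(y,\neg z),\qquad x*y\approx x*i(y,x)
\end{gathered}
\]
say that the maps $T_a$ commute, that $T_aT_a$ is the identity map, and that
\begin{equation}\label{split}
T_a=T_{a\wedge b}T_{a\wedge\neg b},\qquad T_a(x)=T_{a\wedge s(x)}(x)
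\end{equation}
for all $a\in X$, $b\in B$ and $x\in C$. Moreover,
\begin{equation}\label{move}
\pi(T_a(x))=\bigl(s(x),\ t(x)\oplus(a\wedge s(x)),\ u(x),\ v(x)\bigr).
\end{equation}
The orbits of the group generated by the maps $T_a$ will be called \emph{blocks}.

\begin{lm}\label{blocks}
The map $\pi$ is injective on each block.
\end{lm}

\begin{proof}
Let $y=T_{a_1}\cdots T_{a_n}(x)$ and $\pi(y)=\pi(x)$. As $s$ is constant on the block, by \eqref{split} we may assume that $a_l\leq s(x)$ for all $l$. Then \eqref{move} gives $a_1\oplus\dots\oplus a_n=0$. Consider the finite Boolean algebra generated by $a_1,\dots,a_n$. By \eqref{split}, $T_0=T_0T_0$ is the identity map, and each $T_{a_l}$ is the product of the maps $T_a$ over the atoms $a\leq a_l$ of this algebra. Each atom is below $a_l$ for an even number of indices $l$. So $T_{a_1}\cdots T_{a_n}$ is the identity map and $y=x$.
\end{proof}

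We single out five subsets of $C$:
\begin{itemize}
\item $F$ is the union of the blocks of the elements $b\in B$;
\item $G$ is the union of the blocks of the elements $g(b)$, $b\in B$;
\item $K$ is the range of $k$;
\item $L_4$ and $L_5$ are the sets of fixed points of $u'$ and of $v'$, respectively.
\end{itemize}
Each of them is a union of blocks. For $K$ this follows from the identity $k(x,y)*z\approx k(x,t(k(x,y)*z))$, and for $L_4,L_5$ from $u'(x)*y\approx u'(x)$ and $v'(x)*y\approx v'(x)$. Let $D$ be the union of the five sets. Every fundamental operation other than $*$ takes all its values in $D$. Namely, $g(x)\approx g(s(x))$, the values of $i$ lie in $L_4$, and those of $j$ and $m$ lie in $L_5$.

\begin{lm}\label{pairs}
Let $c,d\in D$ be distinct and $\pi(c)=\pi(d)$. Then
\begin{enumerate}
\item one of $c,d$ is in $F$, the other is in $G$, and $F\cap G=\emptyset$;
\item $s(c)=1$ and $1\notin Y$;
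\item $1$ is a join of finitely many members of $X$.
\end{enumerate}
\end{lm}

\begin{proof}
First we note that $\pi$ is injective on each of the five sets. An element $x\in F$ lies in the block of $s(x)$, and an element $x\in G$ lies in the block of $g(s(x))$, so Lemma~\ref{blocks} applies to $F$ and $G$. For $L_4$ and $L_5$ we use \eqref{determined}. For $K$ we use \eqref{determined} together with $\pi(k(x,y))=(v(x),s(y),0,0)$ and $k(x,y)\approx k(v'(x),s(y))$.

The operation $u$ vanishes on $F$, $G$, $K$ and $L_5$. As $c$ and $d$ cannot both be in $L_4$, we get $u(c)=u(d)=0$. In the same way $v(c)=v(d)=0$. By \eqref{determined}, the only element of $L_4\cup L_5$ on which both $u$ and $v$ vanish is $0\in F$. Hence $c,d\in F\cup G\cup K$.

Let $b=s(c)=s(d)$. If $b=v(x)$ for some $x$, then $b=k(x,0)$ and $g(b)=k(x,1)$. The blocks of $b$ and $g(b)$ would then lie in $K$, forcing $c,d\in K$, which is impossible. So $b\notin Y$. Since $s(K)\subseteq Y$, neither $c$ nor $d$ is in $K$, and we may assume that $c\in F$ and $d\in G$.

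We have $t(b)=0$ and $t(g(b))=1$. By \eqref{move}, there are $a_1,\dots,a_n\in X$ with
\[
0=t(c)\oplus t(d)=1\oplus\bigl(b\wedge(a_1\oplus\dots\oplus a_n)\bigr).
\]
Thus $b=1=a_1\vee\dots\vee a_n$, which proves $(ii)$ and $(iii)$. If some $x$ were in $F\cap G$, the same computation for the pair $(x,x)$ would give $s(x)=1$. Then $1$ and $g(1)$, and hence $c$ and $d$, would lie in one block, contradicting Lemma~\ref{blocks}.
\end{proof}

\begin{thm}\label{counterexample}
The variety $\V(\m E)$ is residually finite and has no finite residual bound. Thus the restricted Quackenbush conjecture is false.
\end{thm}

\begin{proof}
In view of Proposition~\ref{large}, it remains to separate any two distinct elements $c,d$ of $\m C$ by a congruence of finite index.

\textbf{Case 1}: $\pi(c)\neq\pi(d)$. Then $\sim_J$ separates them for a suitable maximal ideal $J$ of $B$.

\textbf{Case 2}: $\pi(c)=\pi(d)$ and one of the elements, say $c$, is not in $D$. The block $O$ of $c$ is disjoint from $D$, and $d\notin O$ by Lemma~\ref{blocks}. We have $x*y\in O$ iff $x\in O$, and no other fundamental operation takes a value in $O$. So $O$ and $C\setminus O$ are the classes of a congruence.

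\textbf{Case 3}: $\pi(c)=\pi(d)$ and $c,d\in D$. By Lemma~\ref{pairs} we may assume that $c\in F$ and $d\in G$, and there is an ideal $J$ as in Lemma~\ref{helly}. Put
\[
H=\{x\in G: s(x)=1\text{ modulo }J\}.
\]
Let $\psi$ relate $x$ and $y$ if $x\sim_Jy$ and either both or neither belong to $H$. This equivalence relation has finite index. It separates $d\in H$ from $c\notin G$.

To see that $\psi$ is a congruence, we must show that the $\psi$-classes of the arguments of a fundamental operation determine whether its value is in $H$. We have $x*y\in H$ iff $x\in H$, and $g(x)\in H$ iff $s(x)=1$ modulo $J$. The operations $s,t,u,v,\wedge,\neg$ take their values in $F$, which is disjoint from $H$. Finally, each value $x$ of $i$, $j$, $k$ or $m$ satisfies $s(x)\in Y$, so $x\notin H$ by the choice of $J$.
\end{proof}

\section{Rectangular sets}

We turn to the positive results, and the notation of the last two sections is released. For the rest of the paper, $\m A$ is a finite algebra in a finite signature such that $\V=\V(\m A)$ is residually finite. This section deals with subsets which behave like filters of a semilattice.

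\begin{df}
Let $\eta$ be a congruence of $\m C$. A set $W\subseteq C$ is \emph{$\eta$-rectangular} if for every polynomial $r(x,\bar y)$ of $\m C$, all $a\mathrel\eta a'$ and all $\bar b\mathrel\eta\bar b'$,
\[
r(a,\bar b)\in W\text{ and }r(a',\bar b')\in W\quad\text{imply}\quad r(a,\bar b')\in W.
\]
\end{df}

Let $\m C\in\V$ and let $h:\m C\to\m A$ be a homomorphism. The sets $h^{-1}(\alpha)$, $\alpha\in A$, are its \emph{fibers}. A \emph{test} is a nonempty $\ker h$-rectangular subset of one fiber.

A \emph{letter} is a triple $(f,l,\bar\alpha)$, where $f$ is an operation symbol of arity $n$, $1\leq l\leq n$ and $\bar\alpha\in A^n$. There are finitely many letters. A \emph{translation of shape $(f,l,\bar\alpha)$} is a map
\[
x\mapsto f(b_1,\dots,b_{l-1},x,b_{l+1},\dots,b_n)
\]
with the domain $h^{-1}(\alpha_l)$, whose \emph{parameters} $b_j$ satisfy $h(b_j)=\alpha_j$. For a word $w=\lambda_1\dots\lambda_n$, a translation of shape $w$ is a composition $p_1\circ\dots\circ p_n$ of partial maps, where $p_l$ has the shape $\lambda_l$. If $n\geq 1$, its domain is empty or a fiber. The empty word is the shape of the identity map.

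\begin{lm}\label{states}
Let $W$ be a test and $w$ a word. All nonempty sets $p^{-1}(W)$, where $p$ is a translation of shape $w$, are equal to one another and are tests.
\end{lm}

\begin{proof}
We may assume that $w$ is nonempty. Two translations $p,p'$ of shape $w$ have the form $r(x,\bar b)$ and $r(x,\bar b')$ for one term $r$, with $h(\bar b)=h(\bar b')$. If $a\in p^{-1}(W)$ and $a'\in p'^{-1}(W)$, then $h(a)=h(a')$, so $p'(a)\in W$ by rectangularity. By symmetry the two preimages are equal. To verify that $p^{-1}(W)$ is rectangular for a polynomial $q(x,\bar y)$, apply the rectangularity of $W$ to $r(q(x,\bar y),\bar b)$, and note that the three values of $q$ involved lie in one fiber.
\end{proof}

We denote the set from Lemma~\ref{states} by $Ww$, and leave $Ww$ undefined if there is no nonempty preimage. Then $W(ww')=(Ww)w'$, with one side defined iff the other is. The sets $Ww$ are the \emph{states} of $W$.

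Let $\sigma_W$ relate two elements if they lie in the same fiber and in the same states of $W$. By Lemma~\ref{states}, $\sigma_W$ is preserved by translations, so it is a congruence. If $W$ has $n$ states, the index of $\sigma_W$ is at most $|A|2^n$. Conversely, a congruence below $\ker h$ which saturates $W$ saturates all states of $W$. If such a congruence has finite index, then $W$ has finitely many states.

\begin{thm}\label{fewstates}
There is an integer which bounds the number of states of every test, for all $\m C\in\V$ and all homomorphisms $h:\m C\to\m A$.
\end{thm}

\begin{proof}
Suppose not. We regard $(\m C,h,W)$ as a first-order structure, with unary predicates for $W$ and for the fibers. Being a test is expressed by a set of sentences, and each $Ww$ is defined by a formula which depends only on $w$. A test with at least $n$ states has $n$ states given by words of length less than $n$. As there are finitely many such words, having at least $n$ states is expressed by a sentence. A nonprincipal ultraproduct over $\omega$ therefore gives an $\aleph_1$-saturated structure $(\m C,h,W)$ in which the test $W$ has infinitely many states.

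In this proof, ``state'' means a state of $W$ unless we say otherwise. Call a state \emph{small} if it has finitely many states of its own, and \emph{large} otherwise. Every large state $Q$ has infinitely many large states. Otherwise its large states would lead, by one letter, to only finitely many small states, and $Q$ would have finitely many states altogether. Let $\rho$ be the intersection of $\ker h$ and all congruences $\sigma_R$, where $R$ is a small state. No small state separates a pair in $\rho$.

\textbf{Claim 1.} For each large state $Q$ there is $(a,b)\in\rho$ with $a\in Q$ and $b\notin Q$.

There are countably many small states $R$, and each $\sigma_R$ is definable. If the Claim fails, then by $\aleph_1$-saturation the intersection of $\ker h$ with finitely many of the $\sigma_R$ already saturates $Q$. This intersection has finite index, so $Q$ is small, a contradiction.

Call a word $w$ \emph{live} if $Qw$ is defined and large for some state $Q$. The \emph{run} of $Q$ along $w$ is the set of all states $Qw'$, where $w'$ is a prefix of $w$.

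\textbf{Claim 2.} For every $n$, each live word is a prefix of a live word $w$ with the following property: whenever $Q$ is a state and $Qw$ is defined and large, the run of $Q$ along $w$ has more than $n$ members.

Up to isomorphism, there are finitely many deterministic automata over our alphabet which have at most $n$ states, an initial state and a partial transition function. Such an automaton \emph{reads} a word if all transitions along that word, from the initial state, are defined. Among the live words which extend the given one, choose $w$ which is read by as few of these automata as possible.

Suppose that $Qw$ is large and the run of $Q$ along $w$ has at most $n$ members. The run, with the initial state $Q$ and those transitions $R\mapsto R\lambda$ which stay inside it, is an automaton which reads $w$. Since $Qw$ has infinitely many large states, there is a word $w'$ such that $Qww'$ is large and is not in the run. The word $ww'$ is live, and our automaton does not read it. But every automaton which reads $ww'$ also reads $w$. This contradicts the choice of $w$ and proves Claim 2.

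The empty word is live. So we can choose live words $w_1,w_2,\dots$, each a prefix of the next, such that $w_k$ has the property from Claim 2 for $n_k=|A|\cdot|F_{\V}(k+1)|$. Then $|w_k|\geq n_k$, so these words are prefixes of one infinite word $\lambda_1\lambda_2\dots$

\textbf{Claim 3.} If a translation $q$ of shape $w_k$ has at most $k$ distinct parameters, then $(q(a),q(b))\in\sigma_W$ for all $(a,b)\in\rho$ in its domain.

Otherwise, some state $Q$ separates $q(a)$ from $q(b)$. Then $Qw_k=q^{-1}(Q)$ separates $a$ from $b$, so it is large, and the run of $Q$ along $w_k$ has more than $n_k$ members. Each of them is the preimage of $Q$ under an initial part of the composition $q$. So each is the intersection of a fiber with the preimage of $Q$ under a unary polynomial whose parameters are among those of $q$. There are at most $|F_{\V}(k+1)|$ such polynomials, hence at most $n_k$ such sets. This contradiction proves Claim 3.

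Now we take the signature of $\V$ with the predicates for the fibers, and add constants $a_l,b_l$ for $l\geq0$, as well as constants for the parameters of a translation $p_l$ for each $l\geq1$. Consider the first-order theory which states that
\begin{enumerate}
\item the algebra is in $\V$ and $h$ is a homomorphism to $\m A$;
\item $a_0\neq b_0$, and for each $l\geq1$, $p_l$ has the shape $\lambda_l$ and maps $a_l$ to $a_{l-1}$ and $b_l$ to $b_{l-1}$;
\item for each $k$, every translation of shape $w_k$ with at most $k$ distinct parameters takes the same value at $a_{|w_k|}$ and $b_{|w_k|}$.
\end{enumerate}

Each finite part of this theory can be satisfied in $\m C/\sigma_W$. To see this, take $K$ so large that the finite part involves only indices $k\leq K$ and $l\leq n=|w_K|$. Choose a state $Q$ with $Qw_K$ large, and a translation $p=p_1\circ\dots\circ p_n$ of shape $w_K$ with $p^{-1}(Q)=Qw_K$. By Claim 1 there is $(a_n,b_n)\in\rho$ with $a_n\in Qw_K$ and $b_n\notin Qw_K$. Define $a_l,b_l$ for $l<n$ as $(ii)$ requires. All pairs $(a_l,b_l)$ are in $\rho$, while $a_0\in Q$ and $b_0\notin Q$. So $(ii)$ holds modulo $\sigma_W$. So does $(iii)$, by Claim 3, since a translation of $\m C/\sigma_W$ lifts to one of $\m C$ with the same shape and the same number of distinct parameters.

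By the Compactness Theorem, the theory has a model $\m D\in\V$. By (RF), a congruence $\psi$ of finite index omits $(a_0,b_0)$, and we may assume that $\psi\subseteq\ker h$. Let $k$ be its index, $n=|w_k|$ and $p=p_1\circ\dots\circ p_n$. Replace each parameter of $p$ by a fixed representative of its $\psi$-class. The resulting translation $q$ has the shape $w_k$ and at most $k$ distinct parameters. Hence
\[
a_0=p(a_n)\mathrel\psi q(a_n)=q(b_n)\mathrel\psi p(b_n)=b_0,
\]
a contradiction.
\end{proof}

\begin{cor}\label{boundM}
There is an integer $M$ with the following property. If $\m C\in\V$, $h:\m C\to\m A$ is a homomorphism and $W\subseteq C$ is $\ker h$-rectangular, then $W$ is saturated by a congruence $\tau\subseteq\ker h$ of index at most $M$.
\end{cor}

\begin{proof}
Each nonempty intersection $W'$ of $W$ with a fiber is a test. Let $\tau$ be the intersection of $\ker h$ and the corresponding congruences $\sigma_{W'}$. There are at most $|A|$ of them, and Theorem~\ref{fewstates} bounds their indices.
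\end{proof}

\section{Minimal sets give rectangular sets}

In this section and the next, $\m S\in\V$ is a subdirectly irreducible algebra whose monolith is not of type $\mathbf 1$. As $\m S$ is finite, we may write $\m S=\m B/\theta$, where $\m B$ is a subalgebra of a finite power of $\m A$. Let $\theta^*$ be the unique upper cover of $\theta$, and let $U=e(B)$ be a $(\theta,\theta^*)$-minimal set.

We fix two elements $0,1$ of one trace which are not $\theta$-related. In type $\mathbf 5$ we take $1$ to be the element from (T3) and put $T=\{1\}$. In the types $\mathbf 2$, $\mathbf 3$ and $\mathbf 4$, we let $T$ be the body. In all cases, $T$ is saturated by $\theta|_U$ and every polynomial permutation of $U$ maps $T$ onto $T$. Finally, let $h:\m B\to\m A$ be a coordinate projection with $h(0)\neq h(1)$, and let $\eta=\ker h$.

\begin{lm}\label{twins}
Let $f$ be a unary polynomial of $U$.
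\begin{enumerate}
\item If $f(0)\in T$, then $f(1)\in T$.
\item If $f(1)\in T$ and some $\eta$-twin of $f$ is a permutation, then $f$ is a permutation.
\end{enumerate}
\end{lm}

\begin{proof}
We prove $(i)$ together with the following statement:
\begin{equation}\label{power}
\text{if $f$ is collapsing and $f(1)\in T$, then $f^n(0)=f^n(1)$ for some $n$.}
\end{equation}
This suffices. For if $f$ were a counterexample to $(ii)$, and $f'$ its twin which is a permutation, then $f'^n(0)\mathrel\eta f^n(0)=f^n(1)\mathrel\eta f'^n(1)$. Since $(0,1)\notin\eta$, this contradicts (T1).

In the types $\mathbf 3$ and $\mathbf 4$, both statements hold because $T=\{0,1\}$ is a $\theta^*|_U$-class on which $\theta$ is the equality. In type $\mathbf 5$, a collapsing $f$ satisfies $f(0)=1$ iff $f(1)=1$, and a permutation cannot map $0$ to $1$. Again both statements follow.

Let the type be $\mathbf 2$. We first show that if $f(a)\in T$ for some $a\in T$, then $f(T)\subseteq T$, which gives $(i)$. Suppose that $b\in T$ and $f(b)\notin T$. Then $f$ is collapsing. Consider $q(x)=d(x,f(a),f(x))$. On the trace of $a$ it agrees modulo $\theta$ with the identity map, so it is a permutation. On the trace of $b$ it agrees modulo $\theta$ with $d(x,f(a),f(b))$. The latter polynomial maps $f(a)\in T$ to $f(b)\notin T$, so it is collapsing. Thus the permutation $q$ maps a trace into one $\theta$-class, contrary to (T1).

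To prove \eqref{power}, choose $n\geq1$ so that $f^n\circ f^n=f^n$. We have just seen that $f^n(T)\subseteq T$. Take any $a,b\in f^n(T)$ and consider $q(x)=d(x,f^n(x),a)$. Since $f^n$ is collapsing and fixes $a$, the polynomial $q$ agrees modulo $\theta$ with the identity map on the trace of $a$. So $q$ is a permutation. As $q(a)=a=q(b)$, we get $a=b$. Hence $f^n$ is constant on $T$.
\end{proof}

\begin{prp}\label{rect}
The set $W=e^{-1}(T)$ is $\eta$-rectangular.
\end{prp}

\begin{proof}
Let $\m C\leq\m B^\omega$ consist of the sequences whose entries all lie in one $\eta$-class. It contains each constant sequence $\hat b$, so polynomials of $\m B$, acting coordinatewise, are polynomials of $\m C$. For $x,y\in C$, write $x\equiv y$ if neither is in $W^\omega$, or if both are in $W^\omega$ and $e(x_0)\mathrel\theta e(y_0)$. This is an equivalence relation, and $\hat0\not\equiv\hat1$. Let $\sigma$ be the congruence of all pairs $(x,y)$ such that $p(x)\equiv p(y)$ for every unary polynomial $p$ of $\m C$. By (RF), some congruence $\psi\supseteq\sigma$ of finite index omits $(\hat0,\hat1)$.

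\textbf{Claim.} $\psi$ saturates $W^\omega\cap C$.

Otherwise, after applying $e$, we obtain $y\mathrel\psi z$ with $y\in T^\omega$, $z\in U^\omega$ and $z_j\notin T$ for some $j$. There is a binary polynomial $x\cdot x'$ of $\m C$ which acts in each coordinate $l$ as a polynomial of $U$ with the neutral element $y_l$. In type $\mathbf 2$ we take $d(x,y,x')$. In the other types $y$ is constant, because $(0,1)\notin\eta$, and we use (T2) or (T3). Put $q(x)=x\cdot z$. Then $q(\hat0)\mathrel\psi\hat0$ and $q(\hat1)\mathrel\psi\hat1$. The $j$th coordinate of $q$ maps $y_j\in T$ to $z_j\notin T$, so it is not a permutation of $U$.

Let $p$ be any unary polynomial of $\m C$ and $f=e\circ p\circ q$. The coordinates $f_l$ of $f$, restricted to $U$, are pairwise $\eta$-twins, and $f_j$ is not a permutation. If $f(\hat1)\notin T^\omega$, then $f(\hat0)\notin T^\omega$ by Lemma~\ref{twins}~$(i)$. If $f(\hat1)\in T^\omega$, then no $f_l$ is a permutation, by Lemma~\ref{twins}~$(ii)$ applied to $f_j$. In that case $f_l(0)\mathrel\theta f_l(1)$ for all $l$, and so also $f(\hat0)\in T^\omega$. Either way, $p(q(\hat0))\equiv p(q(\hat1))$. Therefore $q(\hat0)\mathrel\sigma q(\hat1)$, and hence $\hat0\mathrel\psi\hat1$. This contradiction proves the Claim.

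Now suppose that $a\mathrel\eta a'$, $\bar b\mathrel\eta\bar b'$ and $r(a,\bar b),r(a',\bar b')\in W$, but $r(a,\bar b')\notin W$. Let $x^l\in C$ have the entry $a'$ at $l$ and $a$ elsewhere. Similarly, let the tuple $\bar y^l$ of members of $C$ be equal to $\bar b'$ at $l$ and to $\bar b$ elsewhere. Then $r(x^l,\bar y^l)\in W^\omega$, while $r(x^{l'},\bar y^l)\notin W^\omega$ for $l'\neq l$. By the Claim, the elements $x^l$ lie in distinct $\psi$-classes, although $\psi$ has finite index.
\end{proof}

By Corollary~\ref{boundM}, we can fix a congruence $\tau\subseteq\eta$ of $\m B$ which saturates $W$ and has index at most $M$. Since $W\cap U=T$, the relation $\tau|_U$ saturates $T$.

\begin{cor}\label{nonabelian}
If the monolith of $\m S$ has type $\mathbf 3$, $\mathbf 4$ or $\mathbf 5$, then $|S|\leq M$.
\end{cor}

\begin{proof}
In these types $1$ is the only element of $T$ in its $\eta$-class. So $\{1\}$ is a class of $\tau|_U$, as well as of $\theta|_U$. Applying $e$ to a sequence of $\theta$-steps and $\tau$-steps, we see that $\{1\}$ is a class of $(\theta\vee\tau)|_U$. Hence $\theta^*\not\subseteq\theta\vee\tau$. As $\theta^*$ is the only upper cover of $\theta$, it follows that $\tau\subseteq\theta$.
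\end{proof}

\section{The conjecture holds for Taylor algebras}

It remains to treat type $\mathbf 2$. If $\tau\subseteq\theta$, then $|S|\leq M$. So we assume through Proposition~\ref{abelian} that the type is $\mathbf 2$ and that $\nu=\theta\vee\tau$ contains $\theta^*$.

\begin{lm}\label{nutwins}
The relation $\nu|_U$ saturates $T$, and every $\nu$-twin of a permutation of $U$ is a permutation.
\end{lm}

\begin{proof}
The first statement holds for $\theta$ and $\tau$, and it passes to their join by applying $e$. Any two $\nu$-twins are connected by a sequence of $\theta$-twins and $\tau$-twins. A $\theta$-twin of a permutation does not map $(0,1)$ into $\theta$, so it is a permutation. A $\tau$-twin of a permutation maps $1$ into $T$, so it is a permutation by Lemma~\ref{twins}~$(ii)$.
\end{proof}

We now factor out $\theta$ and keep the names $U,T,e,d,0,1,\nu$ for the images in $\m S$. Polynomials of $\m S$ lift to $\m B$, so (T1), (T4) and Lemma~\ref{nutwins} hold in $\m S$, with the equality and the monolith $\mu$ in place of $\theta$ and $\theta^*$. Let
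\[
Z=U\cap[0]_\nu\quad\text{and}\quad N=U\cap[0]_\mu.
\]
Then $\{0,1\}\subseteq N\subseteq Z\subseteq T$. The set $Z$ is closed under $d$, which is a Mal'cev operation on it. This is the block into which we push Mal'cev chains. The trace $N$ is a vector space, whose zero we take to be $0$. On $N$ we have $d(x,y,z)=x-y+z$, since a vector space has no other Mal'cev polynomial.

\begin{lm}\label{onestep}
If $a\mathrel\nu a'$ and $a\neq a'$, then some unary polynomial of $\m S$ with values in $U$ maps $a$ to $0$ and $a'$ to $1$.
\end{lm}

\begin{proof}
Let $R$ be the set of pairs in $Z^2$ of the form $(p(a),p(a'))$, where $p$ is a polynomial with values in $U$. It is reflexive and preserved by $d$, so by Lemma~\ref{malcev} it is an equivalence relation on $Z$. We have $(0,1)\in\mu\subseteq\Cg(a,a')\subseteq\nu$. If we apply $e$ to a Mal'cev chain which witnesses $(0,1)\in\Cg(a,a')$, we get a chain inside $Z$ whose consecutive members are $R$-related. Thus $(0,1)\in R$.
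\end{proof}

\begin{lm}\label{noproduct}
Let $f(x,\bar y)$ be a polynomial of $\m S$ with values in $U$, and let $a\mathrel\nu a'$ and $\bar b\mathrel\nu\bar b'$. If $f(a,\bar b)=f(a,\bar b')=f(a',\bar b)=0$, then $f(a',\bar b')=0$.
\end{lm}

\begin{proof}
Suppose not. After composing $f$ with a polynomial from Lemma~\ref{onestep}, we may assume that $f(a',\bar b')=1$. Let $\m C\leq\m S^\omega$ consist of the sequences whose entries all lie in one $\nu$-class. Let $\varepsilon^l\in C$ have the entry $1$ at $l$ and $0$ elsewhere, and let $\delta$ be the congruence generated by all pairs $(\varepsilon^l,\varepsilon^j)$.

We claim that $(\hat0,\varepsilon^0)\notin\delta$. Let $L$ be the set of sequences in $N^\omega$ which have finitely many nonzero entries, with the sum $0$. Then $\hat0\in L$ and $\varepsilon^0\notin L$. Since $e$ can be applied to any Mal'cev chain, it suffices to show that $p(\varepsilon^l)\in L$ implies $p(\varepsilon^j)\in L$, whenever $l\neq j$ and $p=e\circ p'$ for a unary polynomial $p'$ of $\m C$.

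The two sequences differ at most at $l$ and $j$. The coordinates $p_l$ and $p_j$ of $p$ each map one element of $N$ into $N$, so they map all of $N$ into $N$. The polynomial $d(p_l(x),p_j(x),0)$ is a $\nu$-twin of $d(p_l(x),p_l(x),0)$, which is constant on $N$. By Lemma~\ref{nutwins} it is collapsing, so
\[
p_l(0)-p_j(0)=p_l(1)-p_j(1).
\]
Hence $p_l(1)+p_j(0)=p_l(0)+p_j(1)$. Thus $p(\varepsilon^l)$ and $p(\varepsilon^j)$ have the same sum, and the claim follows.

By (RF), some congruence $\psi\supseteq\delta$ of finite index omits $(\hat0,\varepsilon^0)$. Define $x^l$ and $\bar y^l$ from $a,a',\bar b,\bar b'$ as in the proof of Proposition~\ref{rect}. There are $l\neq j$ with $x^l\mathrel\psi x^j$, and then
\[
\varepsilon^0\mathrel\delta\varepsilon^l=f(x^l,\bar y^l)\mathrel\psi f(x^j,\bar y^l)=\hat0,
\]
a contradiction.
\end{proof}

\begin{prp}\label{abelian}
$|S|\leq M\cdot3^{|F_{\V}(M+1)|}$.
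\end{prp}

\begin{proof}
Consider the digraph on $Z$ with $z\to z'$ iff $d(z',z,0)=1$. It has no loops, and by (T4) all in-degrees and out-degrees are at most one. So it has a proper coloring $\chi$ with three colors, which we extend arbitrarily to $U$.

Choose a set of representatives of the $\nu$-classes. It has at most $M$ elements. Let $\Pi$ be the set of all maps $x\mapsto e(r(x,\bar c))$, where $r$ is a term and $\bar c$ is a tuple of representatives. Then $|\Pi|\leq|F_{\V}(M+1)|$. It suffices to prove that the map
\[
x\mapsto\bigl([x]_\nu,\ (\chi(p(x)))_{p\in\Pi}\bigr)
\]
is injective on $S$.

Let $a\mathrel\nu a'$ and $a\neq a'$. By Lemma~\ref{onestep}, there are a term $r$ and a tuple $\bar b$ such that $e(r(a,\bar b))=0$ and $e(r(a',\bar b))=1$. Let $\bar b'$ be the tuple of representatives with $\bar b\mathrel\nu\bar b'$, and let $p(x)=e(r(x,\bar b'))$. Then $p\in\Pi$ and $p(a),p(a')\in Z$. Define
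\[
\begin{gathered}
g(x,\bar y)=d\bigl(e(r(x,\bar y)),\,e(r(a,\bar y)),\,0\bigr),\\
f(x,\bar y)=d\bigl(g(x,\bar y),\,g(x,\bar b),\,0\bigr).
\end{gathered}
\]
We have $g(a,\bar b)=g(a,\bar b')=0$ and $g(a',\bar b)=1$, so $f$ satisfies the hypothesis of Lemma~\ref{noproduct}. Therefore
\[
d(g(a',\bar b'),1,0)=0=d(1,1,0),
\]
and (T4) gives $g(a',\bar b')=1$. This says that $p(a)\to p(a')$, so $\chi(p(a))\neq\chi(p(a'))$.
\end{proof}

\begin{thm}\label{nottype1}
Let $\m A$ be a finite algebra in a finite signature such that $\V(\m A)$ is residually finite. Then some integer bounds the sizes of all subdirectly irreducible members of $\V(\m A)$ whose monolith is not of type $\mathbf 1$.
\end{thm}

\begin{proof}
The integer $M$ of Corollary~\ref{boundM} depends only on $\m A$. By Corollary~\ref{nonabelian} and Proposition~\ref{abelian}, $M\cdot3^{|F_{\V}(M+1)|}$ is such a bound.
\end{proof}

\begin{cor}\label{taylor}
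Let $\m A$ be a finite algebra in a finite signature which has a Taylor term. If $\V(\m A)$ is residually finite, then it has a finite residual bound.
\end{cor}

\begin{proof}
The variety $\V(\m A)$ omits type $\mathbf 1$.
\end{proof}

\textbf{Remarks.} Every nontrivial idempotent Mal'cev condition implies a Taylor term. So Corollary~\ref{taylor} proves the conjecture under each such condition, while Theorem~\ref{counterexample} shows that it fails without one.

The two theorems fit together as follows. By Theorem~\ref{nottype1}, the algebras from Proposition~\ref{large} have monoliths of type $\mathbf 1$ for all large $n$. In Section 5, a sufficiently long translation collapses the critical pair once it is allowed only a few distinct parameters, and this is what produces an infinite subdirectly irreducible algebra. In the long polynomial \eqref{longpoly}, each step $x\mapsto x*z^r$ remains a permutation however the parameter is changed.

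We do not know whether there is a counterexample with fewer than six elements. Nor do we know whether Corollary~\ref{taylor} extends to locally finite Taylor varieties in a finite signature. Beyond local finiteness, our proof uses the finite generator only to obtain the homomorphism $h$ of Section 6.

\end{document}
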